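\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\de}{\mathop{}\!\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fcr}{\mathcal X}
\newcommand{\pro}{\mathscr P}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]

\title[Mean-field limit and blow-up for inelastic particles]
{Mean-field limit and blow-up for inelastic particles on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

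\begin{document}

\begin{abstract}
We derive the kinetic equation for one-dimensional granular media from the
deterministic dynamics of inelastic point particles, for as long as its solution
stays bounded. We also show that boundedness can be lost: for every strength of
the dissipation, an $L^1$-dense set of smooth, compactly supported data blows up
in finite time.
\end{abstract}

\maketitle

\section{Introduction}

A kinetic equation of Vlasov type is meant to describe many particles, each of
which has a small effect on any other. For Lipschitz forces this is a theorem,
since the solutions depend continuously on the initial measure \cite{Dob}.
The theory now covers bounded forces \cite{JW} and a range of unbounded ones
\cite{HJ,BDJ,DJ}. In all these works the force is a locally integrable function
of the positions.

A separate line of results concerns forces determined by the order of the
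particles. It starts from the one-dimensional Vlasov--Poisson equation
\cite{Tro,Hau}, and was carried by Benedetto, Caglioti and Rossi \cite{BCR} to
alignment models with topological interaction, in which the weights depend on
the proximity rank. There, continuity in the initial measure fails. It is
replaced by a comparison with one solution of bounded density, for which a small
displacement changes few ranks.

The most singular alignment rule of this kind acts only between nearest
neighbors, and only at the instant in which they exchange their ranks. It is a
classical mechanical system: point masses on a line, with inelastic collisions.
Its kinetic equation was obtained formally by McNamara and Young \cite{MY} and by
Benedetto, Caglioti and Pulvirenti \cite{BCP}. The spatially homogeneous version,
known as the granular media equation, has a large theory, reviewed in \cite{Vil}.
For the full equation two basic questions have, to our knowledge, remained open.

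The first is its derivation from the particle system. The force is a Dirac mass
in the relative position, and the same pair can collide many times. The dynamics
can even stop, through infinitely many collisions in finite time. This
\emph{inelastic collapse} does occur in the scaling that leads to the kinetic
equation \cite{BM,BC}.

The second is whether solutions blow up. Classical solutions exist locally in
time, and globally for small data \cite{BCP}. Bounded weak solutions exist
locally in time \cite{Ag}. Carrillo, Shu, Wang and Xu \cite{CSWX} studied blow-up
numerically and heuristically, and constructed a singular solution of infinite
mass.

In this paper we answer both questions.

\vskip.1cm

We now describe the model and the results. Take $N$ equal point masses on $\R$,
with restitution coefficient $1-2\eps$, where $0<\eps<1/2$. If we exchange the
labels at each collision, the particles move freely and pass through each other,
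with the rule
\begin{equation}\label{eq:part}
V_i^+=V_i^--\eps(V_i^--V_j^-),\qquad V_j^+=V_j^-+\eps(V_i^--V_j^-)
\qquad\text{if }X_i=X_j .
\end{equation}
In the quasi-elastic limit $N\to\infty$, $N\eps\to\lambda>0$, the empirical
measure
\[
\mu^N_t=\frac1N\sum_{i=1}^N\delta_{(X_i(t),V_i(t))}
\]
is expected to converge to a solution of
\begin{equation}\label{eq:kin}
\begin{gathered}
\partial_tf_t+v\,\partial_xf_t+\partial_v\bigl(F[f_t]f_t\bigr)=0,\\
F[f](x,v)=\lambda\int|w-v|(w-v)f(x,w)\de w .
\end{gathered}
\end{equation}
This is the kinetic Cucker--Smale equation with communication weight
$\lambda|v-w|\delta(x-y)$. We write $\rho_t=\int f_t\de v$. A \emph{bounded
solution} on $[0,T]$ is a weakly continuous family of probability densities,
uniformly bounded and supported in a fixed compact set, which solves
\eqref{eq:kin} in the sense of distributions. With $\pro$ the Prokhorov distance,
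we prove that

\smallskip\noindent
[Thm.~\ref{teo:part}] for almost all data, the particle dynamics can be continued
as long as no cluster of about $1/\eps$ particles is present;

\smallskip\noindent
[Thm.~\ref{teo:kin}] a bounded, compactly supported datum has a bounded solution
up to a time $T^*$, and $\int_0^{T^*}\|\rho_t\|_\infty\de t=\infty$ if
$T^*<\infty$;

\smallskip\noindent
[Thm.~\ref{teo:mfl}] for every $\lambda$ and every $T<T^*$, particle data close
to $f_0$ do not collapse in $[0,T]$, and
\[
\sup_{t\le T}\pro(\mu_t^N,f_t)\le C\bigl(\pro(\mu_0^N,f_0)+|N\eps-\lambda|\bigr);
\]

\smallskip\noindent
[Thm.~\ref{teo:blow}] for every $\lambda>0$ and $T>0$, the data in $C_c^\infty$
with $T^*\le T$ are dense in $L^1$ among probability densities. For the data we
construct, a fixed fraction of the particles concentrates at one point of the
phase space.

\smallskip
The last two theorems are the main results. The derivation follows the principle
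of \cite{Tro,Hau,BCR}. The new step is to write the force in \eqref{eq:kin} as a
sum over crossings of characteristics, and to match these one by one with the
collisions of the particles.

The blow-up has the following mechanism. Put a small, cold cluster in a stream of
faster particles. The stream slows down while it crosses the cluster, so it
pushes the first particles it meets harder than the last ones. The acceleration
of a particle of the cluster is then a decreasing function of its rank. This is a
topological attraction, whose strength does not depend on the size of the
cluster. It forces the particles to keep colliding. A cluster with velocity
spread $r$ halves that spread in a time proportional to $r$, and these times are
summable. Related effects are known in physics: a clump compressed by a fast
particle in \cite{DLK}, and finite-time cooling under an external gravity in
\cite{VMT}.

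We do not claim that the point mass forms exactly at $T^*$, and we do not
identify the limit dynamics after $T^*$.

Section~\ref{sez:dist} collects what we need on the Prokhorov distance.
Sections~\ref{sez:part} and~\ref{sez:kin} treat the particle system and the
kinetic equation, and Section~\ref{sez:mfl} the limit. In Section~\ref{sez:cool}
we study inelastic particles under a rank-dependent force, and in
Section~\ref{sez:blow} we deduce the blow-up.

\section{Distances and weak convergence}\label{sez:dist}

On $\R^2$ we use the norm $|(x,v)|=|x|+|v|$. By Strassen's theorem \cite{Str},
the Prokhorov distance $\pro(\mu,\nu)$ of two probability measures is the least
$\delta$ for which there are random variables $Z\sim\mu$ and $Z'\sim\nu$ with
\[
\PP(|Z-Z'|>\delta)\le\delta .
\]
It metrizes weak convergence, and it is at most the square root of the
1-Wasserstein distance. When one of the measures has bounded density, it controls
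discrepancies linearly.

\begin{Proposition}\label{prop:disc}
Let $\mu$ and $f\in L^\infty$ be probability measures supported in a ball of
radius $L$. There is $C=C(L,\|f\|_\infty)$ such that, for every interval $J$ and
every convex set $B\subset\R^2$,
\[
\mu(J\times\R)\le C\bigl(|J|+\pro(\mu,f)\bigr),\qquad
\Bigl|\int_Bv\,(\de\mu-\de f)\Bigr|\le C\,\pro(\mu,f).
\]
\end{Proposition}

\begin{proof}
Take an optimal pair $Z\sim\mu$, $Z'\sim f$, and discard the event
$|Z-Z'|>\delta=\pro(\mu,f)$. If $Z\in J\times\R$, then $Z'$ lies in a strip of
width $|J|+2\delta$. If exactly one of $Z,Z'$ is in $B$, then $Z'$ is within
$\delta$ of $\partial B$, and inside the ball this set has area at most $C\delta$.
\end{proof}

Functions with jumps are taken right-continuous, and $g^-$ is the left limit of
$g$. For $I=[s,t]$, we denote by $\Var(g;I)$ the total variation, and sums over
the events in $I$ refer to $(s,t]$. We write $z_{ij}=z_i-z_j$, and
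$\fcr\{\cdot\}$ for an indicator function.

\section{Particle dynamics}\label{sez:part}

\begin{Definition}
An initial datum with distinct positions is \emph{regular} if, when the motion is
constructed collision after collision, two different pairs never collide at the
same time. The motion is then defined on $[0,t_c)$, where $t_c\le\infty$ is the
accumulation time of the collisions.
\end{Definition}

By \eqref{eq:part}, the outgoing velocities are convex combinations of the
incoming ones, so a bound $\max_i|V_i|\le R$ is preserved. At each collision of
$i$ and $j$ the difference $X_{ij}$ changes sign. Hence the values
$u_1,u_2,\dots$ of $V_{ij}^-$ at their successive collisions have alternating
signs, and $|u_{k+1}|\le|u_{k+1}-u_k|$. For $I=[s,t]$ this gives
\begin{equation}\label{eq:alt}
\sum_{\text{collisions of $i,j$ in }I}|V_{ij}^-|
\le|V_{ij}(s)|+\Var(V_i;I)+\Var(V_j;I).
\end{equation}
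The next statement is a local form of the absence of collapse for small $N\eps$,
proved in \cite{BC}.

\begin{Theorem}\label{teo:part}
Almost every initial datum is regular. Consider a regular datum with
$\max_i|V_i|\le R$. Suppose that at a time $s<t_c$ every closed interval of
length $4R\tau$ contains at most $\theta/\eps$ particles, with $\theta\le1/8$.
Then $t_c>s+\tau$ and, on $I=[s,s+\tau]$, for all $i\ne j$,
\begin{equation}\label{eq:var}
\Var(V_i;I)\le3R\theta,\qquad
\sum_{\text{\rm collisions of $i,j$ in }I}|V_{ij}^-|\le3R .
\end{equation}
\end{Theorem}

\begin{proof}
If a datum with distinct positions is not regular, choose a rational time just
before the first simultaneous collision. The state at that time belongs to the
null set of states for which two pairs meet simultaneously under free motion. The
rule \eqref{eq:part} is invertible. So, once the rational time and the finite
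list of earlier collisions are fixed, the datum is a smooth function of that
state. The non-regular data thus lie in a countable union of null sets.

Let $t\in I$ with $t<t_c$, and let $M=\max_i\Var(V_i;[s,t])$. A particle can meet
at most $\theta/\eps$ others during $I$. By \eqref{eq:part} and \eqref{eq:alt},
$M\le\theta(2R+2M)$, which gives \eqref{eq:var} on $[s,t]$.

Suppose that $t_c\le s+\tau$. The positions and the velocities then have limits
at $t_c$. Join two particles if they collide infinitely often, and let
$\mathcal C$ be a connected component of this graph with at least two elements.
The sums in \eqref{eq:var} converge, so all the particles of $\mathcal C$ have
the same limit velocity. They also have the same limit position, hence
$\eps|\mathcal C|\le\theta$. After some time $t_1<t_c$ they collide only with
each other. Let $w$ be the diameter of the set of their velocities at $t_1$,
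which is positive. By \eqref{eq:alt}, their largest variation $M'$ after $t_1$
satisfies $M'\le\theta(w+2M')$, so $M'\le w/6$. The limit velocities then have
diameter at least $2w/3$, a contradiction.
\end{proof}

\section{The kinetic equation in $L^\infty$}\label{sez:kin}

Let $f$ be a bounded solution on $[0,T]$, supported in $|v|\le R$. On this strip
the field $F[f_t]$ is bounded by a constant $A$, but a priori it is only
measurable in $x$. We use the superposition principle \cite[Thm.~8.2.1]{AGS}: a
weakly continuous family of probability measures that solves the continuity
equation for a bounded Borel field is the family of time marginals of a
probability measure on the integral curves of the field. We obtain a probability
space $(\Omega,\PP)$ and curves $(Y_a,U_a)$, $a\in\Omega$, with law $f_t$ at each
time $t$, such that
\[
\dot Y_a=U_a,\qquad\dot U_a=F[f_t](Y_a,U_a),\qquad|U_a|\le R,\qquad
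|\dot U_a|\le A .
\]
For a function $y$ with finitely many zeros we set
\[
J_{s,t}(y)=\sum_{r\in(s,t]:\ y(r)=0}\dot y^-(r).
\]

\begin{lemma}\label{lemma:cross}
There is $C=C(\lambda,R,T,\|f\|_\infty)$ for which the following holds.
\begin{enumerate}[i)]
\item For every $a$, every closed interval $I\subset[0,T]$ and every $d>0$,
\[
\PP\Bigl(b:\ \min_I\bigl(|Y_{ab}|+|U_{ab}|\bigr)\le d\Bigr)\le C(d|I|+d^2).
\]
\item For almost every $a$ and all $s<t$,
\begin{equation}\label{eq:cross}
U_a(t)-U_a(s)=-\lambda\int J_{s,t}(Y_{ab})\de\PP(b),
\end{equation}
and $|J_{s,t}(Y_{ab})|\le C$ for almost every $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a grid of step $d$ in $I$, with at most $|I|/d+1$ points. The curves are
uniformly Lipschitz, so on the event in {\it i)} we have
$|Y_{ab}|+|U_{ab}|\le Cd$ at some grid point. At each grid point this has
probability at most $Cd^2$. This proves {\it i)}. Letting $d\to0$, we see that
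for almost every $b$ all the zeros of $Y_{ab}$ are simple, hence finitely many.

Let $\chi_\gamma\ge0$ be a mollifier in $x$ at scale $\gamma$, let $H_\gamma$ be
its distribution function, and put $y=Y_{ab}$. Then
\[
\int_s^t(\chi_\gamma*F[f_r])(Y_a,U_a)\de r
=-\lambda\int\de\PP(b)\int_s^t\chi_\gamma(y)|\dot y|\dot y\de r .
\]
We have $\chi_\gamma*F\to F$ in $L^1_{\rm loc}(\de r\de x\de v)$, and $f$ is
bounded. So, along a subsequence and for almost every $a$, the left-hand side
converges to $U_a(t)-U_a(s)$ for all $s,t$. The inner integral on the right
equals $\int_s^t|\dot y|\de H_\gamma(y)$, which is bounded by $4R+2AT$ after an
integration by parts. It converges to $J_{s,t}(y)$ if the zeros of $y$ are simple
and $y(s)y(t)\neq0$, which holds for almost every $b$. Dominated convergence
gives {\it ii)}.
\end{proof}

Local existence is known \cite{BCP,Ag}. We give a short proof because we need two
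further properties. Uniqueness will follow from Theorem~\ref{teo:mfl}.

\begin{Theorem}\label{teo:kin}
Let $f_0$ be a bounded probability density with compact support. There are
$T^*\in(0,\infty]$ and a family $(f_t)_{t<T^*}$ with datum $f_0$ which is a
bounded solution on $[0,T]$ for every $T<T^*$. If $T^*<\infty$, then
$\int_0^{T^*}\|\rho_t\|_\infty\de t=\infty$. If $f_0$ is continuous, then
$\|f_t-f_0\|_\infty\to0$ as $t\to0$.
\end{Theorem}

\begin{proof}
Let $f_0$ be supported in $|v|\le R$. Replace $F$ by $F^\gamma=\chi_\gamma*F$ in
\eqref{eq:kin}. The kernel is now locally Lipschitz, and the force points inward
at $v=\pm R$. The classical theory \cite{Dob} gives a global solution $f^\gamma$,
supported in $|v|\le R$. Along its characteristics,
\[
0\le\frac{\de}{\de t}\log f^\gamma=-\partial_vF^\gamma
\le4\lambda R\,\chi_\gamma*\rho^\gamma\le8\lambda R^2\|f^\gamma_t\|_\infty .
\]
Hence $\|f_t^\gamma\|_\infty\le2\|f_0\|_\infty$ for
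$t\le t_0=(16\lambda R^2\|f_0\|_\infty)^{-1}$. Along a subsequence,
$f^\gamma_t$ converges weakly to some $f_t$ for every $t\le t_0$.

We use the averaging lemma of \cite{DL}: if $f^\gamma$ and $g^\gamma$ are bounded
in $L^2$ and $(\partial_t+v\partial_x)f^\gamma=\partial_vg^\gamma$, then the
averages $\int\psi(v)f^\gamma\de v$, with $\psi\in C_c^\infty$, are relatively
compact in $L^2_{\rm loc}$. On $[-R,R]^2$ the function $|w-v|(w-v)$ is a uniform
limit of polynomials. Thus $\rho^\gamma\to\rho$ and
$F^\gamma[f^\gamma]\to F[f]$ strongly in $L^2$ on $|v|\le R$, and $f$ is a
bounded solution.

Uniformly in $\gamma$, we have $f_t^\gamma(z)=(1+O(t))f_0(z')$ with
$|z-z'|=O(t)$. This gives the last assertion. Moreover, for $1<p<\infty$,
\[
\frac{\de}{\de t}\int(f_t^\gamma)^p\le4\lambda R(p-1)
\Bigl(\|\rho_t\|_\infty\int(f_t^\gamma)^p+C_p\|\rho_t^\gamma-\rho_t\|_1\Bigr).
\]
We apply the Gronwall lemma, and let $\gamma\to0$ and then $p\to\infty$. This
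yields
\begin{equation}\label{eq:sup}
\|f_t\|_\infty\le\|f_0\|_\infty
\exp\Bigl(4\lambda R\int_0^t\|\rho_s\|_\infty\de s\Bigr).
\end{equation}
We restart the construction at $t_0$ and iterate. Let $T^*$ be the sum of the
time steps. If $T^*$ is finite, then $\|f_t\|_\infty$ is unbounded, and
\eqref{eq:sup} concludes the proof.
\end{proof}

\section{The mean-field limit}\label{sez:mfl}

We first compare the crossings of two nearby curves.

\begin{lemma}\label{lemma:pair}
On $[s,t]$, let $y$ satisfy $|\dot y|\le2R$ and $|\ddot y|\le2A$. Let $x$ be
continuous and piecewise affine, with $|x-y|\le d$ and $|\dot x-\dot y|\le d$,
where $d>0$. If $|y|+|\dot y|>4d$ on $[s,t]$, then
\begin{multline*}
|J_{s,t}(x)-J_{s,t}(y)|\le(R+2A)\int_s^t\fcr\{|y|\le2d\}\de r\\
+\sum_{r\in\{s,t\}}\Bigl(d\,\fcr\{|y(r)|\le2d\}
+(2R+d)\,\fcr\{|y(r)|\le|x(r)-y(r)|\}\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}
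All the zeros of $x$ and $y$ lie in $\{|y|\le2d\}$. On a connected component
$\Gamma$ of this set we have $|\dot y|>2d$. So $x$ and $y$ are strictly monotone
on $\Gamma$, and each has at most one zero there. If both have a zero in
$\Gamma\cap(s,t]$, the corresponding terms of $J$ differ by at most
$d+2A|\Gamma|$.

If $\Gamma$ contains neither $s$ nor $t$, then $y$ runs between $-2d$ and $2d$ on
$\Gamma$. Both functions have a zero, and $d\le R|\Gamma|$. These components are
accounted for by the integral.

For the other components it remains to consider the case in which only one of the
functions has a zero in $\Gamma\cap(s,t]$. The error is then at most $2R+d$, and
$xy\le0$ at an endpoint $r$ of $\Gamma$. Thus $|y(r)|\le|x(r)-y(r)|\le d$, which
forces $r\in\{s,t\}$.
\end{proof}

\begin{Theorem}\label{teo:mfl}
Let $\lambda>0$, and let $f$ be a bounded solution of \eqref{eq:kin} on $[0,T]$,
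supported in $|v|\le R$. There is $C=C(\lambda,R,T,\|f\|_\infty)$ with the
following property. If a regular datum satisfies $\max_i|V_i|\le R$ and
\[
\delta_0:=\pro(\mu_0^N,f_0)+|N\eps-\lambda|\le1/C,
\]
then $t_c>T$ and
\[
\sup_{t\le T}\pro(\mu^N_t,f_t)\le C\delta_0 .
\]
In particular, if $\eps=\lambda/N$ and the initial data are the first $N$ terms
of an independent sequence with law $f_0$, then almost surely
$\sup_{t\le T}\pro(\mu_t^N,f_t)\to0$. A bounded solution is uniquely determined
by its initial datum.
\end{Theorem}

\begin{proof}
We enlarge $\Omega$ so that it carries an index $i(a)$, uniform in
$\{1,\dots,N\}$, which realizes an optimal coupling at time zero. We write
$(X_a,V_a)$ for the trajectory of the particle $i(a)$, and
\[
e_a=|X_a-Y_a|+|V_a-U_a| .
\]
There is a set $\Omega_0$ with $\PP(\Omega_0)\ge1-\delta_0$ on which
$e_a(0)\le\delta_0$ and \eqref{eq:cross} holds. For $t<t_c$ we put
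\[
\delta(t)=\delta_0+\sup_{a\in\Omega_0}\ \sup_{r\le t}e_a(r).
\]
Then $\pro(\mu_t^N,f_t)\le\delta(t)$ and $\delta(0)\le2\delta_0$. The rule
\eqref{eq:part} reads
\begin{equation}\label{eq:crossN}
V_a(t)-V_a(s)=-N\eps\int J_{s,t}(X_{ab})\de\PP(b),
\end{equation}
where the integrand is zero by convention if $i(a)=i(b)$.

We claim that there are $\tau_0>0$ and $C_1$ such that, if $s<t_c$,
$\delta(s)\le\tau_0$, $\tau\le\tau_0$ and $s+\tau\le T$, then
\begin{equation}\label{eq:step}
t_c>s+\tau,\qquad\delta(s+\tau)\le C_1\delta(s).
\end{equation}
The estimate of the theorem follows by applying this $\lceil T/\tau_0\rceil$
times.

At time $s$, the fraction of particles in an interval of length $4R\tau$ is at
most $\|\rho_s\|_\infty(4R\tau+2\delta(s))+\delta(s)$. For $\tau_0$ small,
Theorem~\ref{teo:part} applies on $I=[s,s+\tau]$ with
$\theta=C(\tau+\delta(s))$. It gives $t_c>s+\tau$, the bound
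$|J_{s,t}(X_{ab})|\le3R$, and the rough estimate
\begin{equation}\label{eq:rough}
\delta:=\delta(s+\tau)\le\delta(s)+(2R+A)\tau+3R\theta\le C\tau_0 .
\end{equation}

Fix $a\in\Omega_0$ and $t\in I$, and put $d=2\delta$. We subtract
\eqref{eq:cross} from \eqref{eq:crossN}. Since both integrands are bounded, the
difference $N\eps-\lambda$ and the labels $b\notin\Omega_0$ contribute at most
$C\delta_0$. By Lemma~\ref{lemma:cross}, the labels for which
$\min_I(|Y_{ab}|+|U_{ab}|)\le4d$ contribute at most $C(\tau\delta+\delta^2)$.
They include all $b\in\Omega_0$ with $i(b)=i(a)$.

To the remaining labels we apply Lemma~\ref{lemma:pair}, with $x=X_{ab}$ and
$y=Y_{ab}$. For the last indicator function we use the sharper bound on positions
\[
|x-y|\le2\delta(s)+2\tau\delta\qquad\text{on }I .
\]
At each time $Y_b$ has a bounded density. Hence the averages in $b$ of the three
terms of the lemma are at most $C\tau\delta$, $C\delta^2$ and
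$C(\delta(s)+\tau\delta)$.

Adding $|X_a-Y_a|\le\delta(s)+\tau\delta$ and taking the supremum in $a$ and $t$,
we arrive at
\[
\delta\le C\delta(s)+C(\tau+\delta)\delta .
\]
By \eqref{eq:rough}, the last term is at most $\delta/2$ if $\tau_0$ is small.
This proves \eqref{eq:step}.

Independent data are almost surely regular, and $\pro(\mu_0^N,f_0)\to0$ by the
law of large numbers. Two bounded solutions with the same datum are then limits
of the same sequence, so they coincide.
\end{proof}

\section{Cooling under a rank-dependent force}\label{sez:cool}

In this section we consider $n\ge8$ inelastic particles whose acceleration is
approximately a decreasing function of the rank. We denote by $\av{\cdot}$ the
average over one or two indices in $\{1,\dots,n\}$. We fix $m\le1/16$, assume
$m/2\le n\eps\le2m$, and take numbers $a_1,\dots,a_n$ with
\begin{equation}\label{eq:a}
\av a=0,\qquad\frac7{8n}\le a_k-a_{k+1}\le\frac1n .
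\end{equation}
In particular $a_1$ and $-a_n$ belong to $[1/3,1/2]$.

\begin{Definition}\label{def:motion}
Let $\omega\in(0,1)$. An \emph{$\omega$-motion} on $[0,S]$ is a family of
Lipschitz functions $x_i$, with $\av x=0$, and of piecewise affine functions
$p_i=p_i(0)+A_i+B_i$, with the following properties.
\begin{enumerate}[(a)]
\item $|\dot x_i-p_i|\le\omega$.
\item Collisions, i.e.\ zeros of the $x_{ij}$, are finitely many and occur one at
a time, at times when no $A_k$ jumps. At a collision, $x_{ij}$ changes sign and
takes the sign of $p_{ij}^-$. The function $B_i$ starts from zero, jumps by
$-\eps p^-_{ij}$ when $i$ collides with $j$, and is otherwise constant.
\item $\Var(A_i;I)\le3|I|+\omega$ for every interval $I$.
\item There is a piecewise constant permutation $\pi(t)$ such that
\[
\Bigl|A_i(t)-\int_0^ta_{\pi_i}\de s\Bigr|\le\omega,\qquad
\pi_i<\pi_j\ \Longrightarrow\ x_i\le x_j+\omega .
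\]
\end{enumerate}
\end{Definition}

In this section $c$ and $C$ are absolute constants, while $C_S$ may depend on $S$
and $m$.

\begin{lemma}\label{lemma:tools}
For an $\omega$-motion the following holds.
\begin{enumerate}[i)]
\item For $I=[s,t]$, as a consequence of {\rm(b)} and {\rm(c)} alone,
\[
\Var(p_i;I)+\frac1m\Var(B_i;I)
\le C\bigl(|I|+\omega+|p_i(s)|+\av{|p(s)|}\bigr).
\]
\item If $\phi$ has bounded variation, then
\[
\Bigl|\int_s^t\phi^-\de A_i-\int_s^t\phi\,a_{\pi_i}\de r\Bigr|
\le\omega\bigl(2\sup|\phi|+\Var\phi\bigr).
\]
\item Suppose $\max_i|p_i(0)|\le1$, and let $(y,q)$ be $(x_i,p_i)$ or
$(x_{ij},p_{ij})$. For $\ell\ge\omega$,
\[
\int_0^Sq^2\fcr\{|y|\le\ell\}\de t\le C_S\ell,\qquad
\int_0^S|q|\,\fcr\{|y|\le\ell\}\de t\le C_S\sqrt\ell .
\]
\item For all permutations $\sigma,\sigma'$ and all $z\in\R^n$,
\begin{gather*}
c\,\av{|z-\av z|}\le\av{|a_{\sigma_i}-a_{\sigma_j}|\,|z_{ij}|}
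\le2\av{|z-\av z|},\\
|\av{(a_{\sigma_i}-a_{\sigma'_i})z_i}|
\le\av{|z_{ij}|\,\fcr\{\sigma_{ij}\sigma'_{ij}<0\}} .
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
By (b), inequality \eqref{eq:alt} holds for the $p_i$. With $M_i=\Var(p_i;I)$, it
gives
\[
\Var(B_i;I)\le2m\bigl(|p_i(s)|+\av{|p(s)|}+M_i+\av M\bigr).
\]
Also $M_i\le3|I|+\omega+\Var(B_i;I)$. Averaging in $i$ we bound $\av M$, and then
we bound each $M_i$. This proves {\it i)}.

Item {\it ii)} follows from (d) by an integration by parts. For {\it iii)}, let
$y_\ell$ be $y$ truncated at $\pm\ell$. The integral $\int q\de y_\ell$ is at
most $\ell(2\sup|q|+\Var q)\le C_S\ell$. By (a), it differs from
$\int q^2\fcr\{|y|\le\ell\}\de t$ by at most $C_S\omega$. The second bound
follows from the Cauchy--Schwarz inequality.

In the first line of {\it iv)} the upper bound is clear. For the lower bound,
given $i$ and $j$, at least $n/4$ indices $k$ satisfy both
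$|\sigma_{ik}|\ge n/8$ and $|\sigma_{jk}|\ge n/8$. We average
$|z_{ij}|\le|z_{ik}|+|z_{jk}|$ over these $k$, use \eqref{eq:a}, and then average
over $i,j$. Finally, one can pass from $\sigma$ to $\sigma'$ by exchanging
adjacent ranks, once for each pair with $\sigma_{ij}\sigma'_{ij}<0$. Each
exchange changes $\av{a_\sigma z}$ by at most $|z_{ij}|/n^2$.
\end{proof}

The next proposition says that the system contracts by a fixed factor in a fixed
time, however large $n$ is and however concentrated the particles are.

\begin{Proposition}\label{prop:cool}
There is an absolute constant $m_0\in(0,1/16]$ such that, for each
$m\in(0,m_0]$, there are $S,\eta,\omega>0$ with the following property. If an
$\omega$-motion on $[0,S]$ satisfies
\[
\max_i\,(p_i^2+|x_i|)\le1,\qquad\av{p^2+|x|}\le\eta\qquad\text{at }t=0,
\]
then
\[
\max_i\,(p_i^2+|x_i|)\le\frac1{10},\qquad\av{p^2+|x|}\le\frac\eta4
\qquad\text{at }t=S .
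\]
\end{Proposition}

\begin{proof}
We choose $S=C_0/m$ with $C_0$ a large absolute constant, then $\eta$ small
depending on $S$, and finally $\omega\le\eta$ small depending on $S$ and $\eta$.
We write $o(1)$ for quantities bounded by $C_S\sqrt\omega$. The items
{\it i)--iv)} are those of Lemma~\ref{lemma:tools}.

By {\it i)} and \eqref{eq:alt}, the quantities $|x_i|$, $|p_i|$, $\Var p_i$, and
the sum of $|p^-_{ij}|$ over the collisions of any given pair, are at most $C_S$.
By (a), $|\av p|\le\omega$. By (c), the jumps of $A_i$ are at most $\omega$. So,
for a function of $p$ with Lipschitz derivative, treating the increments of $A_i$
to first order gives a total error $o(1)$.

\smallskip\noindent
{\it Step 1: the total energy.}
Let $k_i$ be the rank of $x_i$, counted from the left, and set
\[
\Phi=-\av{a_{k_i}x_i}=\tfrac12\av{|a_{k_i}-a_{k_j}|\,|x_{ij}|},\qquad
E=\tfrac12\av{p^2}+\Phi .
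\]
By {\it iv)}, $E$ is comparable with $\av{p^2+|x|}$. The function $\Phi$ is
Lipschitz in time, with derivative $-\av{a_{k_i}\dot x_i}$. By {\it ii)}, the
change of $E$ which is not due to collisions equals
\[
\int_s^t\av{(a_{\pi_i}-a_{k_i})p_i}\de r+o(1).
\]
The permutations $\pi$ and $k$ order a pair differently only if
$|x_{ij}|\le\omega$. So the integral is $o(1)$, by {\it iv)} and {\it iii)}. A
collision with relative speed $u=|p_{ij}^-|$ lowers $E$ by
$\eps(1-\eps)u^2/n$. Therefore
\begin{equation}\label{eq:energy}
E(t)+\frac m4D(s,t)\le E(s)+o(1),\qquad
D(s,t):=\frac1{n^2}\sum_{\text{collisions in }(s,t]}u^2 .
\end{equation}
In particular $E\le C\eta$ on $[0,S]$, and $D(0,S)\le C\eta/m$.

\smallskip\noindent
{\it Step 2: the energy of one particle.}
Let $\zeta_j=\sup_t(|x_j|+|p_j|)$. Take a grid of step $\eta^{1/4}$ in $[0,S]$.
By {\it i)} and Step~1,
\[
\sup_t|p_j|\le C\Bigl(\eta^{1/4}+\sum_{s\text{ in the grid}}|p_j(s)|\Bigr).
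\]
Since $\av{|p|}\le C\sqrt\eta$, this and (a) give
$\av\zeta\le C_S\eta^{1/4}$. Put $\ell=\eta^{1/8}$, and call \emph{core} the set
of indices with $\zeta_j\le\ell$. All but a fraction $C_S\ell$ of the particles
are in the core.

Let $\psi(x)=-a_nx$ for $x\ge0$, and $\psi(x)=-a_1x$ for $x\le0$. If
$x_i>2\ell$, then by (d) we have $\pi_j<\pi_i$ for every $j$ in the core. The
case $x_i<-2\ell$ is symmetric. Hence
\begin{equation}\label{eq:outside}
|a_{\pi_i}+\psi'(x_i)|\le C_S\ell\qquad\text{if }|x_i|>2\ell .
\end{equation}
Fix $i$ and let $e=p_i^2/2+\psi(x_i)$. By {\it ii)}, {\it iii)} and
\eqref{eq:outside}, the change of $e$ which is not due to collisions is at most
$C_S\sqrt\ell$. A collision with $j$ changes $e$ by
\[
-\eps(1-\eps/2)(p_{ij}^-)^2-\eps\,p_j^-p_{ij}^- .
\]
The last terms add up to at most $C_S\av\zeta$. Thus
\begin{equation}\label{eq:one}
e(t)+\frac\eps2\sum_{\text{collisions of $i$ in }(s,t]}(p_{ij}^-)^2
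\le e(s)+C_S\sqrt\ell .
\end{equation}
Since $e(0)\le1/2$, for small $\eta$ the right-hand side is at most $1$ when
$s=0$. In particular
\begin{equation}\label{eq:two}
|p_i|\le2\qquad\text{on }[0,S].
\end{equation}

Suppose that $e(S)>1/30$. By \eqref{eq:one}, $e\ge1/40$ on $[0,S]$. So
$|p_i|\ge1/5$ whenever $|x_i|\le2\ell$, and the same holds for $p_i^-$. By
{\it iii)}, the time that $i$ spends in $|x|\le2\ell$ is at most $C_S\ell$.

Let $j$ be in the core, and let $I$ be an interval inside which $i$ and $j$ do
not collide, say with $x_i>x_j\ge-\ell$. By (d), \eqref{eq:outside}, {\it i)} and
\eqref{eq:two}, the increment of $p_i$ over $I$ is at most
\[
-\frac{|I|}3+C_S\ell+Cm(|I|+5)\le-\frac{|I|}4+1,
\]
provided $m_0$ and $\eta$ are small. By \eqref{eq:two}, $|I|\le20$.

So $i$ collides at least $S/20-1$ times with each of at least $n/2$ particles of
the core, and $|p_{ij}^-|\ge1/6$ at each of these collisions. Then
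\eqref{eq:one} gives $m(S/20-1)\le288$, which is false for $C_0$ large. We
conclude that $p_i^2+|x_i|\le3e\le1/10$ at time $S$.

\smallskip\noindent
{\it Step 3: decay of the total energy.}
We need a lower bound for the dissipation $D$. We use a variant of Bony's
interaction functional \cite{Bon},
\[
\Lambda=\av{\sgn(x_{ij})\,p_{ij}|p_{ij}|},\qquad|\Lambda|\le C\eta .
\]
Consider a collision of $k$ and $l$ with relative speed $u$. The terms $(k,l)$
and $(l,k)$ increase $\Lambda$ by at most $4u^2/n^2$. For any other index $j$ we
have $\sgn x_{kj}=\sgn x_{lj}$. The jumps of $p_k$ and $p_l$ are opposite, so
$p_{kj}|p_{kj}|+p_{lj}|p_{lj}|$ changes by at most $2\eps u^2$. Altogether, the
collisions increase $\Lambda$ by at most $5D(0,S)$.

The function $\sgn(x_{ij})|p_{ij}|$ has variation at most $C_S$. By {\it ii)},
the rest of the change of $\Lambda$ equals
\[
2\int_0^S\av{\sgn(x_{ij})|p_{ij}|(a_{\pi_i}-a_{\pi_j})}\de t+o(1).
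\]
By (d), $\sgn(x_{ij})(a_{\pi_i}-a_{\pi_j})=-|a_{\pi_i}-a_{\pi_j}|$ unless
$|x_{ij}|\le\omega$. Using {\it iii)} and {\it iv)}, we obtain
\begin{equation}\label{eq:L1}
c\int_0^S\av{|p|}\de t\le5D(0,S)+C\eta+o(1)\le\frac{C\eta}m .
\end{equation}

Collisions do not change $\av{xp}$. Moreover
$|\av{a_{\pi_i}x_i}+\Phi|\le\omega$, by {\it iv)}. Hence {\it ii)} gives the
virial identity
\[
\av{xp}(S)-\av{xp}(0)=\int_0^S\bigl(\av{p^2}-\Phi\bigr)\de t+o(1).
\]
By \eqref{eq:two}, $|\av{xp}|\le C\eta$ and $\av{p^2}\le2\av{|p|}$. Together with
\eqref{eq:L1}, this yields $\int_0^SE\de t\le C\eta/m$. By \eqref{eq:energy},
\[
E(S)\le\frac{C\eta}{mS}+o(1)=\frac{C\eta}{C_0}+o(1).
\]
For $C_0$ large and $\omega$ small, this gives $\av{p^2+|x|}\le\eta/4$ at time
$S$.
\end{proof}

\section{Blow-up}\label{sez:blow}

Fix $\lambda>0$ and $\alpha\in(0,1)$ with $m:=\lambda\alpha\le m_0$. We consider
data of the form
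\begin{equation}\label{eq:data}
f_0=h_0+\varphi .
\end{equation}
The \emph{stream} $h_0\ge0$ is continuous, has compact support and has mass
$1-\alpha$. The \emph{cluster} $\varphi\ge0$ is bounded, has mass $\alpha$, and
is supported near a point $(x_0,v_0)$. We assume that
\begin{equation}\label{eq:point}
\int h_0(x_0,v)\de v>0,\qquad v_0<v\quad\text{for all }(x,v)\in\supp h_0 .
\end{equation}
By translation and Galilean invariance we take $x_0=v_0=0$. The velocities of the
stream then lie in an interval $[\kappa,R]$ with $\kappa>0$. We put
\[
G=\lambda\int v^2h_0(0,v)\de v>0 .
\]

Let $T$ be small, and let $\varphi$ be supported in $|x|+|v|\le T$. We take
$\eps=\lambda/N$ and independent initial data with law $f_0$. The indices $i,j$
and the averages $\av\cdot$ refer to the $n$ particles of the cluster. The index
$b$ refers to the particles of the stream, and $w_b=V_b(0)$. Almost surely
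$n\eps\to m$, the initial empirical measure of the stream converges, and the data
are regular both with and without the cluster. We fix such a realization.

In this section the constants may depend on $\lambda$ and $h_0$, but not on $T$,
$\varphi$ or $N$. Let $\xi(t)=\min_iX_i(t)$ be the left edge of the cluster, and
let $t_b$ be the time at which $b$ reaches $\xi$, if it does.

\begin{lemma}\label{lemma:stream}
For $T$ small and $N$ large, $t_c>2T$ and the following holds on $[0,2T]$.
\begin{enumerate}[i)]
\item $|V_i|\le CT$. Each $b$ meets each particle of the cluster at most once,
and after $k$ such collisions
\[
V_b=(1-\eps)^kw_b+O(T)\ge\kappa/2 .
\]
\item There are $\varpi(T)$, vanishing as $T\to0$ and independent of $\varphi$,
and $\nu_N$, vanishing as $N\to\infty$, such that for all $s<t$
\[
\Bigl|\eps\sum_{s<t_b\le t}w_b-G(t-s)\Bigr|\le\varpi(T)(t-s)+\nu_N .
\]
\item For all $t$ and all $L>0$,
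\[
\eps\,\#\{b:\ 0\le X_b(t)-\xi(t)\le L\}\le C(L+\nu_N).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:disc}, an interval of length $8RT$ initially contains at
most $CT/\eps$ particles of the stream. Since $n\eps+CT\le1/8$,
Theorem~\ref{teo:part} applies on $[0,2T]$. By \eqref{eq:var}, the collisions
with particles of the stream contribute at most $CT$ to the variation of any
velocity.

By \eqref{eq:alt}, the largest variation $M$ in the cluster satisfies
$M\le CT+n\eps(2T+2M)$. Hence $|V_i|\le CT$. A collision with $i$ replaces $V_b$
by $(1-\eps)V_b+\eps V_i$, which gives the formula in {\it i)}. As long as
$k\le n$ we have $V_b\ge7\kappa/8-CT\ge\kappa/2$. So $b$ is faster than all the
particles of the cluster and cannot meet any of them twice. Thus $k$ never
exceeds $n$, and {\it i)} is proved.

Let $(\bar X_b,\bar V_b)$ be the motion of the stream without the cluster, with
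the same $\eps$. It satisfies $|\bar V_b-w_b|\le CT$. In both systems the
particles of the stream are faster than $\xi$, since $|\dot\xi|\le CT$. The
particles on the left of $\xi$ collide only with each other, and none comes back
from the right. Hence the two motions coincide on the left of $\xi$, and they
have the same times $t_b$.

It follows that the set of $b$ with $s<t_b\le t$ lies between the two sets
\[
\bigl\{b:\ 0<\xi(s)-\bar X_b(s)\le(\bar V_b(s)\mp CT)(t-s)\bigr\},
\]
which correspond to convex regions of the phase space. We apply
Theorems~\ref{teo:kin} and~\ref{teo:mfl} to $h_0/(1-\alpha)$, with parameter
$\lambda(1-\alpha)$. They show that $N^{-1}\sum_b\delta_{(\bar X_b,\bar V_b)}$
converges, uniformly in $s\le2T$, to a density $h_s$, and that
$\|h_s-h_0\|_\infty\to0$ as $s\to0$. In the two regions $|x|\le CT$ on the
support of $h_s$, and $h_0$ is continuous. So the integral of $\lambda vh_s$ over
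either region, divided by $t-s$, tends to $G$ uniformly as $T\to0$.
Proposition~\ref{prop:disc} and $w_b=(1+O(T))\bar V_b$ now give {\it ii)}.

Finally, $X_b-\xi$ increases with speed at least $\kappa/4$. A particle counted
in {\it iii)} either has $t_b\ge t-4L/\kappa$, or starts in $[\xi(0),\xi(0)+L]$.
We conclude by {\it ii)} and Proposition~\ref{prop:disc}, enlarging $\nu_N$ if
necessary.
\end{proof}

The impulse that a particle of the stream gives to the cluster is almost the same
for all its members. We subtract this common part, and set
\[
Q_i=V_i-\eps\sum_{b:\ X_b\ge X_i}w_b .
\]
A similar variable is a first integral when the alignment is linear \cite{AC}.
Note that $Q_{ij}=V_{ij}$ whenever $X_i=X_j$. So the collisions inside the
cluster obey \eqref{eq:part} also in the variables $Q_i$.

Let $S,\eta,\omega$ be as in Proposition~\ref{prop:cool}, with $\omega\le1/20$,
and let $g=n\eps G$. We say that the cluster \emph{has size $r$} at a given time
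if the numbers
\[
z_i=\frac{(Q_i-\av Q)^2+g|X_i-\av X|}{r^2}
\]
satisfy $\max_iz_i\le1$ and $\av z\le\eta$. A cluster of size $r/2$ also has size
$r$.

\begin{lemma}\label{lemma:half}
For $T$ small there is $r_0>0$, independent of $\varphi$, such that the following
holds for each $r\le r_0$ and all $N$ large enough, depending on $r$. If the
cluster has size $r$ at a time $s\le T$, then it has size $r/2$ at time
$s+Sr/g$. Between these times its diameter in the phase space is at most $Cr$.
\end{lemma}

\begin{proof}
We take $r_0$ so small that $Sr_0/g\le T$ for large $N$, and $N$ so large that
$\nu_N\le r^2$. Define
\[
a_k=\frac{(1-\eps)^{k-1}-1}{n\eps}+\bar a,\qquad k=1,\dots,n,
\]
where $\bar a\in[0,1]$ is chosen so that $\av a=0$. Then \eqref{eq:a} holds and
$|a_k-\bar a|\le1$. We use the rescaled variables
\[
\sigma=\frac{g(t-s)}r,\qquad x_i=\frac{g(X_i-\av X)}{r^2},\qquad
p_i=\frac{Q_i(t)-\av{Q(s)}}r+\bar a\sigma ,
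\]
and we show that they form an $\omega$-motion for $\sigma\in[0,S]$. We write
$o(1)$ for quantities bounded by $C(\varpi(T)+T+\sqrt r)$.

We have already observed that (b) holds. If $i$ is the $k$-th particle of the
cluster met by $b$, we write $k=k(b,i)$. By {\it i)} of
Lemma~\ref{lemma:stream}, at that collision $Q_i$ jumps by
\[
\eps(V_b^--V_i^--w_b)=\eps w_b\bigl((1-\eps)^{k-1}-1\bigr)+O(\eps T).
\]
With $\tau_b=n\eps^2w_b/r$, we therefore have
\begin{equation}\label{eq:A}
A_i(\sigma)=\sum_{b\text{ meets $i$ in }(0,\sigma]}
\tau_b\bigl(a_{k(b,i)}-\bar a+O(T)\bigr)+\bar a\sigma .
\end{equation}
In the rescaled time, {\it ii)} of Lemma~\ref{lemma:stream} says that, for every
interval $I\subset[0,S]$,
\begin{equation}\label{eq:flux}
\sum_{b\text{ reaches $\xi$ during }I}\tau_b=|I|+o(1).
\end{equation}

Suppose for the moment that the spatial diameter of the cluster stays below
$r^{3/2}$. Then a particle of the stream crosses the cluster in a rescaled time
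$o(1)$. By {\it iii)} of Lemma~\ref{lemma:stream}, at any instant the particles
of the stream which are inside the cluster have $\sum\tau_b=o(1)$, and
\begin{equation}\label{eq:QV}
|Q_{ij}-V_{ij}|\le Cr^{3/2}.
\end{equation}
By \eqref{eq:A} and \eqref{eq:flux}, $\Var(A_i;I)\le2|I|+o(1)$, which is (c).
Then {\it i)} of Lemma~\ref{lemma:tools} gives $|p_i|\le C$, so $|V_{ij}|\le Cr$
by \eqref{eq:QV}. The spatial diameter thus stays below $Cr^2$, which is less
than $r^{3/2}$ for $r_0$ small. By continuity, the provisional assumption holds
on all of $[0,S]$. This also proves the last assertion of the lemma.

To construct $\pi$, consider the particles $b$ which cross the whole cluster
during $(0,S]$, in the order of the times $t_b$. The other terms in \eqref{eq:A}
have total weight $o(1)$. Starting from $\sigma=0$, assign to these particles
consecutive time slots of lengths $\tau_b$, and put $\pi_i=k(b,i)$ on the slot of
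$b$. By \eqref{eq:flux}, the slots have total length $S+o(1)$. We cut them at
$S$, and on any remaining time we let $\pi$ be the true rank.

Again by \eqref{eq:flux}, each point of the slot of $b$ is within $o(1)$ of the
times at which $b$ meets the cluster. So \eqref{eq:A} gives
\[
A_i(\sigma)=\int_0^\sigma a_{\pi_i}\de\sigma'+o(1).
\]
If $b$ meets $i$ before $j$, then $x_i<x_j$ when it meets $i$. Since
$|\dot x_{ij}|\le C$, we have $x_i\le x_j+o(1)$ on the slot of $b$. This is (d).
It also gives $\av p=\av A=o(1)$, and then (a) follows from \eqref{eq:QV}.

For $T$ and $r_0$ small, all the errors are at most $\omega$, and
Proposition~\ref{prop:cool} applies. Since $|\av p|\le1/20$, at $\sigma=S$ the
numbers $(p_i-\av p)^2+|x_i|$ are at most $1/4$, and their average is at most
$\eta/4$. This means that the cluster has size $r/2$.
\end{proof}

\begin{Theorem}\label{teo:blow}
Let $\lambda>0$ and $\alpha\in(0,1)$, with $\lambda\alpha\le m_0$. Let
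$h_0\ge0$ be continuous, with compact support and mass $1-\alpha$, and let
$(x_0,v_0)$ satisfy \eqref{eq:point}. For every sufficiently small $T>0$ there is
a neighborhood $\mathcal U$ of $(x_0,v_0)$ such that the following holds for
$f_0=h_0+\varphi$, whenever $\varphi\ge0$ is bounded, has mass $\alpha$ and is
supported in $\mathcal U$.
\begin{enumerate}[i)]
\item Take $\eps=\lambda/N$ and independent initial data with law $f_0$. Almost
surely, for large $N$ there is no inelastic collapse in $[0,T]$, and the
particles that start in $\mathcal U$ satisfy
\[
\lim_{N\to\infty}\ \sup_{T/2\le t\le T}\ \max_{i,j}
\bigl(|X_{ij}(t)|+|V_{ij}(t)|\bigr)=0 .
\]
\item The solution of \eqref{eq:kin} with datum $f_0$ blows up:
\[
T^*\le T,\qquad\int_0^{T^*}\|\rho_t\|_\infty\de t=\infty .
\]
\end{enumerate}
Consequently, for all $\lambda>0$ and $T>0$, the probability densities in
$C_c^\infty(\R^2)$ with $T^*\le T$ are dense in $L^1$ among all probability
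densities.
\end{Theorem}

\begin{proof}
For large $N$ we have $mG/2\le g\le2mG$. Take $r_0$ as in
Lemma~\ref{lemma:half}, and so small that $2Sr_0/g\le T/2$. By {\it iii)} of
Lemma~\ref{lemma:stream}, if $\mathcal U$ is small enough, the cluster has size
$r_0$ at time zero for large $N$.

Fix an integer $K$. For large $N$ we can apply Lemma~\ref{lemma:half} at the
scales $r_0,r_0/2,\dots,2^{-K}r_0$. The cluster reaches the size $2^{-K}r_0$ at
the time
\[
\sum_{k<K}\frac{S\,2^{-k}r_0}g\le\frac T2 .
\]
From then on we apply the lemma repeatedly at the fixed scale $2^{-K}r_0$, until
we pass the time $T$. On $[T/2,T]$ the diameter of the cluster is thus at most
$C2^{-K}r_0$. Since $K$ is arbitrary, {\it i)} follows.

Since $n/N\to\alpha$, every weak limit point of $\mu_T^N$ has an atom of mass at
least $\alpha$. If $T^*>T$, Theorem~\ref{teo:mfl} would give
$\mu_T^N\rightharpoonup f_T\in L^\infty$. Hence $T^*\le T$, and
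Theorem~\ref{teo:kin} completes the proof of {\it ii)}.

For the last assertion, let $\tilde f\in C_c^\infty$ be a probability density.
Take $h_0=(1-\alpha)\tilde f$, a point satisfying \eqref{eq:point}, and a smooth
$\varphi$ as above. Then $\|f_0-\tilde f\|_1\le2\alpha$, and $\alpha$ can be
taken arbitrarily small.
\end{proof}

\end{document}
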